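\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\nn}{\mathbf n}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Ergoregions without horizons are unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Friedman's ergoregion instability, for scalar and electromagnetic fields, on every
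smooth stationary asymptotically flat space-time whose ergosurface is regular and timelike at
one point. Neither analyticity nor unique continuation across the ergosurface is assumed. In
axial symmetry we obtain an exponentially growing mode for every large azimuthal number.
\end{abstract}

\tableofcontents

\section{Introduction}

A stationary space-time has an \emph{ergoregion} if its stationary Killing vector is spacelike
somewhere. The conserved energy of a test field can then be negative. In the Kerr space-time,
waves of negative energy are absorbed by the horizon. Without a horizon they can neither be
absorbed nor escape, and whatever they radiate to infinity makes their energy more negative
still. The resulting instability is a standard argument against rapidly rotating ultracompact
stars and other horizonless alternatives to black holes.

Friedman~\cite{Friedman} argued in 1978, heuristically, that this mechanism always operates,
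both for scalar and for electromagnetic fields. Moschidis~\cite{Moschidis} proved that the scalar
wave equation has solutions with unbounded non-degenerate energy, \emph{provided} that it has a
unique continuation property across the ergosurface. This left three questions open: whether the
instability occurs without that hypothesis, whether it occurs for Maxwell fields, and whether
there are exponentially growing modes, as approximate and numerical calculations in axial symmetry
suggest. We answer the first two for every smooth metric whose ergosurface is regular and
timelike at one point (Theorem~\ref{T:general}), and the third for axisymmetric metrics
(Theorem~\ref{T:axi}). The proofs apply to $p$-form fields in all dimensions, and use no field
equations for the metric.

Our starting point is the idea with which Chru\'sciel, Nguyen, Tod and Vasy~\cite{CNTV} proved that
asymptotically flat Maxwell fields inherit stationarity. A field which oscillates at a real
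non-zero frequency is an eigenfunction, with positive eigenvalue, of an operator of Laplace type
on the asymptotic end. If its energy is finite, it therefore vanishes there. In the present
problem, this prevents negative energy from being stored in oscillations which are visible from
outside the ergoregion.

Section~\ref{S:history} reviews what was known and gives examples. Section~\ref{S:eq} sets up
the equations and excludes real frequencies. Section~\ref{S:axi} treats axisymmetric metrics, by
a spectral argument. Section~\ref{S:general} treats general stationary metrics, where that argument
is not available. The last two sections are independent of each other.

We obtain no growth rate without axial symmetry. We also leave open the non-axisymmetric case in
which the ergosurface has no regular timelike point.

\section{Earlier results and examples}\label{S:history}

Growing scalar modes of rotating stars were computed in a WKB approximation by Comins and
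Schutz~\cite{CS}, and numerically by Yoshida and Eriguchi~\cite{YE}. Other ultracompact
objects, and electromagnetic perturbations, are studied in \cite{CPCC,MCDP}. These works concern
particular models. We know of no earlier proof that growing modes exist on a general
axisymmetric background, and of no earlier proof of Friedman's assertion for Maxwell fields on
a general background, even an analytic one.

The theorem of \cite{Moschidis} provides a scalar wave with smooth compactly supported data whose
non-degenerate energy has infinite upper limit as $t\to\infty$. It also allows a horizon disjoint
from the ergoregion, which we do not consider. Its hypothesis says that waves which vanish outside
the ergoregion vanish also near some point of its boundary. This holds when the metric is analytic
near that point, or has a suitable second Killing vector. For smooth coefficients, unique
continuation across timelike hypersurfaces can fail~\cite{AB}. In Section~\ref{S:general} we
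follow \cite{Moschidis} in taking weak limits of time translates and pairing them with the
original solution. What is new is the way in which the pairing is made to vanish: we produce
negative energy with a source which lies entirely \emph{outside} the ergoregion.

A simple class of examples is
\[
 g=-dt^2+|dx-\beta\,dt|^2\qquad\text{on }\R\times\R^n ,
\]
where $\beta(x)$ is a smooth, compactly supported, divergence-free vector field. The ergoregion is
$\{|\beta|>1\}$. Suppose that it is not empty and that $1$ is a regular value of $|\beta|^2$. The
hypersurface $\{|\beta|=1\}$ is timelike wherever $\beta$ is not normal to it. Each of its
components has such points, since the flux of $\beta$ through that component is zero. Hence
Theorem~\ref{T:general} applies to every such $\beta$. If $\beta$ is an axisymmetric multiple of
$\partial_\varphi$, then Theorem~\ref{T:axi} applies too.

\section{The equations}\label{S:eq}

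\subsection{Space-times and fields}

Throughout, $n\ge2$ and $M=\R\times\Sigma$. Here $\Sigma$ is a connected oriented $n$-manifold
without boundary, which is the union of a compact set and an end $\{r>R\}\subset\R^n$. The metric
$g$ is smooth and Lorentzian, $T=\partial_t$ is a Killing vector, and the slices
$\Sigma_t=\{t\}\times\Sigma$ are spacelike, with future unit normal $\nn$. On the end we assume
\begin{equation}\label{AF}
 g_{\mu\nu}-\eta_{\mu\nu}=O_\infty(r^{-\tau})\qquad\text{for some }\tau\in(0,1],
\end{equation}
where $\eta$ is the Minkowski metric and $f=O_\infty(r^{-\tau})$ means that
$\partial^\alpha f=O(r^{-\tau-|\alpha|})$ for all $\alpha$. The slices are then Cauchy surfaces.

We regard $\nu:=g(T,T)$ as a function on $\Sigma$. The ergoregion is $\{\nu>0\}$. Let $U$ be the
component of $\{\nu<0\}$ which contains a neighbourhood of infinity, and let $K:=\Sigma\setminus U$,
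a compact set. We call $\R\times\partial U$ the \emph{ergosurface}.

Fix $p$ with $0\le p\le n-1$. We study $(p+1)$-forms $F$ on $M$ which satisfy
\begin{equation}\label{Max}
 dF=0,\qquad \delta F=0 ,
\end{equation}
where $\delta=-\iota^\mu\nabla_\mu$ is the formal adjoint of $d$. For $p=1$ these are Maxwell's
equations. For $p=0$ and $F=d\phi$ they reduce to the scalar wave equation. We put
$\Box=-(d\delta+\delta d)$, which acts on components as $g^{\mu\nu}\partial_\mu\partial_\nu$ plus
lower-order terms. The product which $g$ induces on forms is written $\la\cdot,\cdot\ra$, and is
extended bilinearly to complex forms. Norms are taken with the Riemannian metric $dt^2+g|_\Sigma$,
and $\|F(t)\|$ is the $L^2(\Sigma_t)$-norm of all components of $F$. Thus $\|F(t)\|^2$ is the
non-degenerate energy.

The energy-momentum tensor
\[
 Q(Y,Z)=\re\la\iota_YF,\iota_Z\bar F\ra-\tfrac12\,g(Y,Z)\la F,\bar F\ra
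\]
is positive definite in $F$ when $Y$ and $Z$ are future timelike. For every form $F$ and vector
$Y$, with $\alpha\wedge*\beta=\la\alpha,\beta\ra\vol$,
\begin{align}
 (\operatorname{div}Q)(Y)&=-\re\la\delta F,\iota_Y\bar F\ra-\re\la\iota_YdF,\bar F\ra,\label{div}\\
 \iota_{Q(Y,\cdot)^\sharp}\vol&=\tfrac12\re\big(\iota_YF\wedge*\bar F
   +(-1)^pF\wedge\iota_Y{*\bar F}\big).\label{current}
\end{align}
By \eqref{div} with $Y=T$ and $Y=\nn$, solutions of \eqref{Max} conserve the \emph{energy}
$E[F]=\int_{\Sigma_t}Q(T,\nn)$, and satisfy
\begin{equation}\label{Gron}
 \|F(t)\|\le Ce^{C|t-s|}\|F(s)\| .
\end{equation}
We write $E(F,F')$ for the polarisation of $E$.

\subsection{Time-harmonic fields}

The following theorem is proved in \cite[Section~5]{CNTV} by positive commutator and Carleman
estimates, in the tradition of \cite{FH}.

\begin{theorem}[\cite{CNTV}]\label{T:CNTV}
Let $\hat\gamma$ be a Riemannian metric on $\{r>R\}$ with
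$\hat\gamma_{ij}-\delta_{ij}=O_\infty(r^{-\tau})$, and let $\Delta_{\hat\gamma}$ be its
non-negative Laplacian. Let $H=\Delta_{\hat\gamma}\otimes\mathrm{Id}+W$ act on $\C^N$-valued
functions, where $W$ is a formally self-adjoint first-order operator with coefficients
$O_\infty(r^{-\tau})$. If $\lambda>0$, $\psi\in L^2$ and $H\psi=\lambda\psi$, then $\psi=0$.
\end{theorem}

We will also use Aronszajn's theorem~\cite{Ar}: a solution of a smooth second-order elliptic system
with real scalar principal part, on a connected manifold, vanishes identically if it vanishes on
a non-empty open set.

\begin{proposition}\label{P:Rellich}
Let $\omega\in\R\setminus\{0\}$, and let $F=e^{-i\omega t}u$, with $\Lie_Tu=0$, be a weak solution
of \eqref{Max} on $\R\times U$. If $u\in L^2(U)$, then $u=0$ on $U$.
\end{proposition}

\begin{proof}
On $U$ the matrix $g^{ij}$ is positive definite, so $\Box F=0$ is an elliptic equation for $u$,
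and $u$ is smooth. Write
\[
 g=-V^2\vartheta^2+\gamma,\qquad \vartheta=dt+\theta,\qquad u=\vartheta\wedge e+b,
\]
where $V,\theta,\gamma,e,b$ are defined on $U$, and put $d_\theta=d+i\omega\,\theta\wedge$. For
forms $a$ and $a'$ on $U$,
\[
 d\big(e^{-i\omega t}(a+\vartheta\wedge a')\big)
 =e^{-i\omega t}\big(d_\theta a+d\theta\wedge a'-\vartheta\wedge(i\omega a+d_\theta a')\big).
\]
This gives the equations $dF=0$. Pairing $F$ with the same expression, for compactly supported
$a$ and $a'$, gives the equations $\delta F=0$. With adjoints taken for $\gamma$, the result is
\begin{align}
 d_\theta e&=-i\omega b, & d_\theta^*(Vb)&=i\omega V^{-1}e,\label{ev}\\
 d_\theta b&=-d\theta\wedge e, & d_\theta^*(V^{-1}e)&=-(d\theta\wedge)^*(Vb).\label{con}
\end{align}
Set $\psi=(\psi_1,\psi_2)=(V^{-1/2}e,V^{1/2}b)$ and $\mathfrak d=V^{1/2}d_\theta V^{1/2}$. Then
\eqref{ev} and \eqref{con} become
\[
 \mathcal D\psi:=(-i\mathfrak d^*\psi_2,\,i\mathfrak d\psi_1)=\omega\psi,\qquad
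 \mathcal C\psi:=(\mathfrak d^*\psi_1,\,\mathfrak d\psi_2)-\ell\psi=0,
\]
where $\ell=O_\infty(r^{-1-\tau})$ is a bundle map built from $dV$ and $d\theta$. The operator
$H=\mathcal D^2+\mathcal C^*\mathcal C$ is formally self-adjoint, and $H\psi=\omega^2\psi$. Its
principal part is that of $\mathfrak d^*\mathfrak d+\mathfrak d\mathfrak d^*$, with the scalar
symbol $V^2|\xi|^2_\gamma$.

On the end, express $\psi$ in the $\gamma$-orthonormal frame obtained from the coordinate frame by
the Gram--Schmidt process. Multiply $\psi$ by $V^{n/2}$, so as to pass to the measure of
$\hat\gamma=V^{-2}\gamma$. By \eqref{AF}, $H$ now has the form required in Theorem~\ref{T:CNTV}.
Hence $\psi$ vanishes near infinity, and by Aronszajn's theorem it vanishes on $U$.
\end{proof}

\section{Axisymmetric case}\label{S:axi}

Here we suppose that the circle $\R/2\pi\mathbb Z$ acts effectively on $\Sigma$, with generator
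$\Phi$, and that the induced action on $M$ preserves $g$. The absence of horizons is expressed by
the condition
\begin{equation}\label{A}
 \text{at each point, $T+c\,\Phi$ is timelike for some $c\in\R$.}
\end{equation}
Nothing is assumed about the regularity of the ergosurface.

\begin{theorem}\label{T:axi}
Suppose that \eqref{A} holds and that the ergoregion is not empty. For every integer $m$ with
$|m|$ sufficiently large, there are $\omega\in\C$ and a smooth solution $F\ne0$ of \eqref{Max}
such that
\[
 \Lie_TF=-i\omega F,\qquad\Lie_\Phi F=imF,\qquad\|F(0)\|<\infty,\qquad\im\omega>0 .
\]
\end{theorem}

Note that $F=d(i\omega^{-1}\iota_TF)$, so for $p=0$ this is a mode of the scalar wave equation.

For fixed $m$ the energy has only finitely many negative directions, so a theorem of Pontryagin
attaches them to eigenvalues of the evolution. Such methods are familiar for the Klein--Gordon
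equation, see e.g.\ \cite{LNT}. Proposition~\ref{P:Rellich} excludes real non-zero eigenvalues.
The remaining difficulty is that all the negative directions might belong to Jordan blocks at
$\omega=0$. We bound the length of such blocks by a power of $m$, and then remove them with a
frequency filter which hardly changes a wave packet of negative energy.

By complex conjugation we may assume $m>0$. Constants will not depend on $m$.

\subsection{Preliminaries about the energy}

At $t=0$, the form $F$ is determined by the pull-backs $B$ and $D$ of $F$ and $*F$ to $\Sigma_0$.
Equations \eqref{Max} consist of the constraints $dB=0=dD$ and of a symmetric hyperbolic system
$i\partial_tF=\cA F$ which preserves them. Let $\cH_m$ be the Hilbert space of $L^2$ data which
satisfy the constraints and $\Lie_\Phi F=imF$. The evolution is a strongly continuous group
$\cU(t)=e^{-it\cA}$ on $\cH_m$. It preserves the bounded Hermitian form $E$, and
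$\|\cU(t)\|\le Ce^{C|t|}$ by \eqref{Gron}.

\begin{lemma}\label{L:index}
There are $c>0$ and an integer $L\le Cm^n$ such that $E[F]\ge c\|F\|^2$ on a closed subspace of
$\cH_m$ of codimension at most $L$.
\end{lemma}

\begin{proof}
The admissible values of $c$ in \eqref{A} form an open interval at each point. A partition of
unity and an average over the circle therefore give an invariant function
$\Omega\in C_c^\infty(\Sigma)$ such that $X=T+\Omega\Phi$ is timelike everywhere. We use
\eqref{current} with $Y=\Phi$. The two terms there have the same pull-back to $\Sigma_0$, because
$\Phi$ is tangent to $\Sigma_0$ and the $(n+1)$-form $B\wedge\bar D$ vanishes. Thus
\[
 E[F]=\int_{\Sigma_0}Q(X,\nn)\pm\re\int_{\Sigma_0}\alpha\wedge\bar D,\qquad
 \alpha:=\Omega\,\iota_\Phi B .
\]
The first term is at least $2c\|F\|^2$, for some $c>0$. Since $d\iota_\Phi B=imB$, we have
$\|d\alpha\|\le Cm\|F\|$.

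Choose $\chi\in C_c^\infty(\Sigma)$ equal to one near $\operatorname{supp}\Omega$, and embed a
neighbourhood of $\operatorname{supp}\chi$ isometrically in a closed oriented $n$-manifold. Suppose
that $\alpha$ is orthogonal to the eigenforms of the Hodge Laplacian of that manifold with
eigenvalues at most $\Lambda^2$, where $\Lambda\ge1$. By Weyl's law this imposes at most
$C\Lambda^n$ linear conditions on $F$. The Hodge decomposition then reads
$\alpha=d\alpha_1+\alpha_2$, with $\|\alpha_1\|\le\Lambda^{-1}\|\alpha\|$ and
$\|\alpha_2\|\le\Lambda^{-1}\|d\alpha\|$. As $d(\chi D)=d\chi\wedge D$, an integration by parts
gives
\[
 \Big|\int\alpha\wedge\chi\bar D\Big|\le\|\alpha_1\|\,\|d\chi\wedge D\|+\|\alpha_2\|\,\|\chi D\|
 \le Cm\Lambda^{-1}\|F\|^2 .
\]
It suffices to take $\Lambda$ equal to a large multiple of $m$.
\end{proof}

\begin{lemma}\label{L:real}
Eigenvectors of $\cA$ in $\cH_m$ are smooth, and $\cA$ has no real non-zero eigenvalue.
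\end{lemma}

\begin{proof}
An eigenvector defines a weak solution $F=e^{-i\omega t}u$ of \eqref{Max}. It satisfies
$(\Box+c'(\Lie_\Phi^2+m^2))F=0$ for every constant $c'$. As an equation for $u$, this has the scalar
principal symbol $g^{ij}\xi_i\xi_j+c'\xi(\Phi)^2$. A non-zero covector which annihilates $T$ and
$\Phi$ is spacelike, by \eqref{A}. So on any given compact subset of $\Sigma$ the equation is
elliptic for large $c'$, and $u$ is smooth. If $\omega$ is real and non-zero, then $u=0$ on $U$ by
Proposition~\ref{P:Rellich}, and on $\Sigma$ by Aronszajn's theorem.
\end{proof}

\begin{lemma}\label{L:packet}
There are $\omega_0\in\R\setminus\{0\}$, $c>0$ and, for all large $m$, smooth compactly supported
data $F_m\in\cH_m$ such that
\[
 \|F_m\|=1,\qquad E[F_m]\le-c,\qquad\|(\cA-m\omega_0)F_m\|\le Cm^{1/2}.
\]
\end{lemma}

\begin{proof}
Free orbits of the circle action are dense, so there is one in the ergoregion. Near it use
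coordinates $(\varphi,z)$, with $\Phi=\partial_\varphi$ and with the orbit at $z=0$. All forms
$k,\varepsilon,\varepsilon',\Pi$ below have constant coefficients, and their algebraic properties
refer to the metric at $z=0$.

Since $T$ is spacelike, there is a null covector $k$ with $k(T)k(\nn)<0$. By \eqref{A},
$k(\Phi)\neq0$. After rescaling, $k=-\omega_0dt+d\sigma$ with $\omega_0\ne0$ and
$\sigma=\varphi+k_jz^j$. Let $\varepsilon$ be the wedge product of $p$ orthonormal covectors
which are orthogonal to $k$ and $dt$, and let $\Pi=k\wedge\varepsilon$. Then $k\wedge\Pi=0$ and
$\iota_{k^\sharp}\Pi=0$. It follows that $*\Pi=k\wedge\varepsilon'$ for some $\varepsilon'$, that
the energy-momentum tensor of $\Pi$ is $k\otimes k$, and that the principal symbol of $\cA$ at
$(z=0,d\sigma)$ maps $\Pi$ to $\omega_0\Pi$.

Let $a_m=e^{im\sigma}\zeta(m^{1/2}z)$, with $0\neq\zeta\in C_c^\infty(\R^{n-1})$. Pull
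$\varepsilon$ and $\varepsilon'$ back to $\Sigma_0$, and define data in $\cH_m$ by
\[
 B=(im)^{-1}d(a_m\varepsilon),\qquad D=(im)^{-1}d(a_m\varepsilon').
\]
On their support $|z|\le Cm^{-1/2}$. Therefore $F=a_m\Pi+F'$, where
$m\|F'\|+\|F'\|_{H^1}\le Cm^{1/2}\|a_m\|$. Hence $\|(\cA-m\omega_0)F\|\le Cm^{1/2}\|a_m\|$ and
$E[F]=(k(T)k(\nn)+o(1))\|a_m\|^2$. Now normalise.
\end{proof}

\subsection{Growing modes}

Recall that a Pontryagin space is the orthogonal sum of a Hilbert space and of a negative definite
space of finite dimension $\kappa$. Its non-positive subspaces have dimension at most $\kappa$.
If $e^{-it\cA}$ is a strongly continuous group of isometries of such a space, then $\cA$ is
self-adjoint for the indefinite product. Pontryagin's theorem (\cite{Pontryagin},
\cite[Chapter~IX]{Bognar}) states that $\cA$ then has a non-positive invariant subspace of
dimension $\kappa$, contained in its domain, on which all its eigenvalues satisfy $\im\omega\ge0$.

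For a function $f(\omega)=\int\check f(t)e^{-i\omega t}dt$ such that $\check f$ decays fast
enough, we set $f(\cA)=\int\check f(t)\,\cU(t)\,dt$.

\begin{proof}[Proof of Theorem~\ref{T:axi}]
Suppose that $\cA$ has no eigenvalue with $\im\omega>0$ on $\cH_m$. We derive a contradiction for
large $m$. Let $G(\omega)=\exp(-\omega^2/m^{3/2})$, and let $L$ be as in Lemma~\ref{L:index}. We
first claim that
\begin{equation}\label{pos}
 E\big[(1-G(\cA))^LF\big]\ge0\qquad\text{for all }F\in\cH_m .
\end{equation}
By Lemma~\ref{L:index}, the null space $\mathcal N$ of the form $E$ is finite-dimensional, and
$\cH_m/\mathcal N$ is a Pontryagin space with $\kappa\le L$. The group $\cU(t)$ acts on it by
isometries. Let $\mathcal S$ be the subspace given by Pontryagin's theorem. Its preimage in $\cH_m$
is finite-dimensional and invariant under $\cU(t)$, so the eigenvalues of $\cA$ on $\mathcal S$ are
eigenvalues of $\cA$ on $\cH_m$. By our assumption and Lemma~\ref{L:real}, they are all zero.

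Since $G(0)=1$, the operator $(1-G(\cA))^L$ annihilates $\mathcal S$. It is symmetric for $E$,
because $\check G$ is real and even. Its range is therefore $E$-orthogonal to $\mathcal S$. A vector
of negative energy orthogonal to $\mathcal S$ would span, together with $\mathcal S$, a
non-positive subspace of dimension $\kappa+1$. This is impossible, and \eqref{pos} follows.

Put $f=1-(1-G)^L$, which is a linear combination of Gaussians. We will show that
\begin{equation}\label{small}
 \|f(\cA)F_m\|\le Cm^{-1/8}.
\end{equation}
By Lemma~\ref{L:packet} this gives $E[(1-f(\cA))F_m]<0$ for large $m$, contradicting \eqref{pos}.

Let $Y=m^{1/4}$, and consider $\omega=x+iy$ in the strip $|y|\le Y$. If $|x|\le m|\omega_0|/2$,
then $|G|\le e^{1/m}$ and $|\arg G|\le Cm^{-1/4}$. Hence $|1-G|\le1$ and $|f|\le2$. If
$|x|\ge m|\omega_0|/2$, then $|G|\le2\exp(-x^2/m^{3/2})$. As $L\le Cm^n$, it follows that
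$|f|\le Cm^n\exp(-x^2/m^{3/2})$. The function
\[
 f_1(\omega)=\frac{f(\omega)}{\omega-m\omega_0-2iY}
\]
is holomorphic in the strip, and these bounds show that its $L^2$-norm on the lines $y=\pm Y$ is at
most $Cm^{-1/2}$. By Plancherel's theorem $\|e^{Y|t|}\check f_1\|_{L^2}\le Cm^{-1/2}$, and so
\[
 \|f_1(\cA)\|\le C\int|\check f_1(t)|\,e^{C|t|}dt\le Cm^{-1/2}Y^{-1/2}=Cm^{-5/8}.
\]
Since $f(\cA)F_m=f_1(\cA)(\cA-m\omega_0-2iY)F_m$, Lemma~\ref{L:packet} yields \eqref{small}.

Thus $\cA$ has an eigenvalue with $\im\omega>0$. The eigenvector is smooth by
Lemma~\ref{L:real}.
\end{proof}

\section{General stationary case}\label{S:general}

We now drop axial symmetry. The energy then has infinitely many negative directions, which cannot
be separated into sectors, and there may be waves which vanish on all of $\R\times U$. Our only
hypothesis, besides those of Section~\ref{S:eq}, is that the ergosurface is regular and timelike
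at one point:
\begin{equation}\label{E}
 g^{-1}(d\nu,d\nu)>0\quad\text{at some }q\in\partial U .
\end{equation}

\begin{theorem}\label{T:general}
Assume \eqref{E}. There is a smooth real solution $F_0=dA$ of \eqref{Max}, where $A$ solves
$\Box A=0$ and has compactly supported Cauchy data, such that
\begin{equation}\label{growth}
 \lim_{S\to\infty}\ \inf_{t_0\in\R}\ \frac1S\int_{t_0}^{t_0+S}\|F_0(t)\|^2_{L^2(\mathcal K)}\,dt
 =\infty
\end{equation}
for every compact neighbourhood $\mathcal K$ of $K$. In particular, the local energy of $F_0$ is
unbounded as $t\to\infty$.
\end{theorem}

\begin{remark}
Suppose that the ergoregion is not empty and that $d\nu\ne0$ on $\partial U$. Then \eqref{E} holds
unless the ergosurface is a Killing horizon. Indeed, on $\partial U$ the gradient of $\nu$ is
orthogonal to the null vector $T$, so it is either spacelike or a multiple of $T$.
\end{remark}

\begin{remark}
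If $F$ is any other solution, then $F+cF_0$ has unbounded local energy as $t\to\infty$ for all but
at most one value of $c$.
\end{remark}

\subsection{Definitions}

An \emph{exterior source} is a smooth $(p+1)$-form $P$ with compact support in $\R\times U$. Let
$A_+$ and $A_-$ be the retarded and advanced solutions of $\Box A_\pm=\delta P$; see \cite{BGP}
for their existence and uniqueness. Since $\Box\delta A_\pm=0$, uniqueness gives $\delta A_\pm=0$.
Therefore $F_\pm:=dA_\pm$ satisfies $\delta F_\pm=-\delta P$, and
\[
 F_P:=F_+-F_-
\]
solves \eqref{Max}. The map $P\mapsto F_P$ commutes with time translations. Now $F_P=F_+$ at late
times, $F_+=0$ at early times, and $d\iota_TF_+=\Lie_TF_+$. So \eqref{div} and two integrations by
parts give
\begin{equation}\label{work}
 E[F_P]=\re\int_M\la\delta F_+,\iota_T\bar F_+\ra\,\vol=\re\int_M\la\Lie_TP,\bar F_+\ra\,\vol .
\end{equation}

A real weak solution $\Psi\in L^2_{\rm loc}(M)$ of \eqref{Max} is \emph{confined} if it vanishes on
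$\R\times U$.

\begin{lemma}\label{L:orth}
If $P$ is a real exterior source and $\Psi$ is confined, then $E(F_P,\Psi)=0$ at almost every time.
\end{lemma}

\begin{proof}
The polarisation of \eqref{div} remains valid when one of the two forms is smooth and the other is
a distribution. For $F_\pm$ and $\Psi$, with $Y=T$, its right-hand side is a multiple of
$\la\delta P,\iota_T\Psi\ra=0$. As $\Psi$ is supported in $\R\times K$, the function
$t\mapsto E(F_\pm,\Psi)$ is constant. It vanishes at early times for $F_+$, and at late times for
$F_-$.
\end{proof}

\subsection{Sketch of the proof}

Null geodesics of negative energy never enter $U$, so in geometric optics an exterior source
produces only positive energy. However, a wave of spatial frequency $\lambda$ and slightly negative
energy has a tail which reaches a distance of order $\lambda^{-2/3}$ into $U$. This is the familiar
Airy layer at a caustic~\cite{Ludwig}. In Section~\ref{S:neg} we place a source in this layer and
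obtain a solution with negative energy.

Suppose that this solution stays bounded in the mean. In Section~\ref{S:decay} we deduce from
Proposition~\ref{P:Rellich} that it decays in the mean on $U$, so that suitable time translates
converge weakly to a confined solution. In Section~\ref{S:growth}, compensated compactness shows
that the limit has negative energy, while Lemma~\ref{L:orth} shows that its energy is zero. We never
need to know whether non-zero confined solutions exist.

\subsection{Negative energy from an exterior source}\label{S:neg}

\begin{proposition}\label{P:neg}
Assume \eqref{E}. There is a real exterior source $P$ with $E[\Lie_TF_P]<0$.
\end{proposition}

\begin{proof}
The energy of a complex field is the sum of the energies of its real and imaginary parts. It
therefore suffices to find a complex source.

\smallskip\noindent\emph{Step 1: the geometry near $q$.}
Take coordinates $x=(x^1,x')$ centred at $q$, with $x^1=\nu$. Near $q$ we have $U=\{x^1<0\}$, and
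$a:=g^{11}(0)>0$ by \eqref{E}. Let $\xi$ be the covector $g(T,\cdot)$ at $q$, extended with constant
coefficients. Since $\xi(T)=0$, we have $\xi=d\sigma$ with $\sigma=\xi_jx^j$. At $x=0$,
\[
 g^{\mu j}\xi_j=T^\mu,\qquad
 \partial_l(g^{ij})\,\xi_i\xi_j=-\partial_l\big(g(T,T)\big).
\]
Consequently
\begin{equation}\label{Taylor}
 g^{0j}\xi_j=1+O(|x|),\qquad g^{ij}\xi_j=O(|x|),\qquad g^{ij}\xi_i\xi_j=-x^1+O(|x|^2).
\end{equation}
Let $\varepsilon$ be the wedge product of $p$ covectors with constant coefficients which, at $q$,
are orthonormal and orthogonal to $\xi$ and $dt$. Then $\iota_T\varepsilon=0$ and
$\la dt\wedge\varepsilon,\xi\wedge\varepsilon\ra=1+O(|x|)$.

For large $\lambda$ introduce the variables
\[
 s=\lambda^{1/3}t,\qquad y=\lambda^{2/3}x^1,\qquad z=\lambda^{1/2}x' .
\]
Given $w(s,y,z)$, write $[w]=\chi(x^1)\,e^{i\lambda\sigma}w$, where $\chi$ is a fixed cut-off
function with small support, equal to one near $0$. We only use functions $w$ which are smooth in
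$s$, of Schwartz class in $y$ and compactly supported in $z$, on a fixed interval $|s|\le s_0$. We
write $\mathcal O(\lambda^\beta)$ for a form whose $L^2(\Sigma_t)$-norm is at most
$C\lambda^\beta v_\lambda^{1/2}$ for $|s|\le s_0$. Here $v_\lambda=\lambda^{-2/3-(n-1)/2}$ is the
Jacobian of the spatial rescaling. We claim that
\begin{equation}\label{model}
 \Box([w]\varepsilon)=2\lambda^{4/3}\big[(i\partial_s-\mathsf H)w\big]\varepsilon
 +\mathcal O(\lambda^{7/6}),\qquad \mathsf H:=-\tfrac12(a\partial_y^2+y).
\end{equation}
Derivatives of $\chi$ contribute $\mathcal O(\lambda^{-\infty})$, and the lower-order terms of
$\Box$ contribute $\mathcal O(\lambda)$. What remains is $[\,\cdot\,]\varepsilon$ applied to
\[
 -\lambda^2g^{ij}\xi_i\xi_j\,w+2i\lambda g^{\mu j}\xi_j\partial_\mu w
 +g^{\mu\nu}\partial_\mu\partial_\nu w .
\]
On the support of $w$ we have $|x|\le C\lambda^{-1/2}(1+|y|)$. By \eqref{Taylor}, the three terms
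are $\lambda^{4/3}yw$, $2i\lambda^{4/3}\partial_sw$ and $\lambda^{4/3}a\,\partial_y^2w$, with errors
of order $\lambda$, $\lambda^{7/6}$ and $\lambda^{7/6}$ respectively. This proves \eqref{model}.

\smallskip\noindent\emph{Step 2: the energy produced by a source in the layer.}
Let $k=h(s)v(y)\zeta(z)$, where
\[
 h\in C_c^\infty((-s_0,s_0);\C),\qquad v\in C_c^\infty((-\infty,0)),\qquad
 \zeta\in C_c^\infty(\R^{n-1}),
\]
with $v\ge0$, $v\ne0$ and $\|\zeta\|_{L^2}=1$. For large $\lambda$,
\[
 P:=i\lambda^{1/3}[k]\,dt\wedge\varepsilon
\]
is an exterior source. Since $\xi^\sharp=T+O(|x|)$, it satisfies
$\delta P=\lambda^{4/3}[k]\varepsilon+\mathcal O(\lambda)$.

The Stark operator $\mathsf H$ is self-adjoint on $L^2(\R)$. After a Fourier transform in $y$,
$e^{-is\mathsf H}$ is a translation followed by multiplication by a polynomial phase, so it
preserves the Schwartz class (see \cite{AH}). Hence
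\[
 w(s)=-\frac i2\int_{-s_0}^se^{-i(s-s')\mathsf H}k(s')\,ds'
\]
is admissible in \eqref{model}, and $2(i\partial_s-\mathsf H)w=k$. It follows that
$\Box(A_+-[w]\varepsilon)=\mathcal O(\lambda^{7/6})$, and this difference vanishes near $s=-s_0$. We
apply the $H^1$ energy estimate for $\Box$ on a time interval of length $2s_0\lambda^{-1/3}$. It
shows that the difference and its first derivatives are $\mathcal O(\lambda^{5/6})$. Thus
\[
 F_+=i\lambda[w]\,\xi\wedge\varepsilon+\mathcal O(\lambda^{5/6}),\qquad
 \Lie_TP=i\lambda^{2/3}[\partial_sk]\,dt\wedge\varepsilon .
\]
Inserting this in \eqref{work} gives
\begin{equation}\label{asym}
 E[F_P]=|\det g(q)|^{1/2}\lambda^{4/3}v_\lambda
 \Big(\re\int\partial_sk\;\bar w\,ds\,dy\,dz+O(\lambda^{-1/6})\Big).
\end{equation}
Let $(\cdot,\cdot)$ be the product of $L^2(dy\,dz)$. The equation for $w$ gives
$-\re(k,\partial_sw)=\partial_s(\mathsf Hw,w)$. The leading term in the bracket is therefore
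\begin{equation}\label{spec}
 \big(\mathsf Hw(s_0),w(s_0)\big)=\frac14\int\omega\,|\hat h(\omega)|^2\,d\mu(\omega),\qquad
 \hat h(\omega)=\int e^{i\omega s}h(s)\,ds ,
\end{equation}
where $\mu$ is the spectral measure of $v$ for $\mathsf H$.

\smallskip\noindent\emph{Step 3: choice of $h$.}
We have $\Lie_TF_P=F_{\Lie_TP}$, and $\lambda^{-1/3}\Lie_TP$ is the source associated with $h'$. By
\eqref{asym} and \eqref{spec}, it suffices to find $h\in C_c^\infty(\R)$ with
\begin{equation}\label{sign}
 \int\omega^3|\hat h(\omega)|^2\,d\mu(\omega)<0 ,
\end{equation}
and then to take $s_0$ and $\lambda$ large, in this order. The generalised eigenfunctions of
$\mathsf H$ are translates of an Airy function, and the density of $\mu$ is a positive constant times
\[
 \Big|\int v(y)\operatorname{Ai}\big(-a^{-1/3}(y+2\omega)\big)\,dy\Big|^2 .
\]
For $\omega<0$ and $y<0$ the argument of $\operatorname{Ai}$ is positive, so $\operatorname{Ai}$ is
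positive, and the density does not vanish. Hence \eqref{sign} holds whenever
$0\ne\hat h\in C_c^\infty((-\infty,0))$. Since $\mu$ is finite, \eqref{sign} persists when such an
$h$ is approximated in the Schwartz topology by compactly supported functions.
\end{proof}

\subsection{Decay in the mean outside the ergoregion}\label{S:decay}

On $T$-invariant forms put $d_\omega=e^{i\omega t}d\,e^{-i\omega t}$ and
$\delta_\omega=e^{i\omega t}\delta\,e^{-i\omega t}$.

\begin{lemma}\label{L:freq}
Let $K'\subset U$ and $J\subset\R\setminus\{0\}$ be compact, and let $\epsilon>0$. There is a
constant $C$ such that
\[
 \|u\|_{L^2(K')}\le\epsilon\|u\|+C\big(\|d_\omega u\|+\|\delta_\omega u\|\big)
\]
for all $\omega\in J$ and all smooth $T$-invariant $(p+1)$-forms $u$ with compact support in
$\Sigma$.
\end{lemma}

\begin{proof}
Otherwise there are $\omega_l\to\omega\in J$ and $u_l$ with $\|u_l\|_{L^2(K')}=1$,
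$\|u_l\|\le1/\epsilon$ and $\|d_{\omega_l}u_l\|+\|\delta_{\omega_l}u_l\|\to0$. The operator
$d_\omega+\delta_\omega$ is elliptic on $U$, because the square of its symbol is
$g^{ij}\xi_i\xi_j$. So $u_l$ is bounded in $H^1_{\rm loc}(U)$. A subsequence converges weakly in
$L^2(\Sigma)$ and strongly in $L^2(K')$. The limit $u$ satisfies $d_\omega u=0=\delta_\omega u$ and
$\|u\|_{L^2(K')}=1$, contrary to Proposition~\ref{P:Rellich}.
\end{proof}

\begin{lemma}\label{L:mean}
Let $F_1$ be a smooth solution of \eqref{Max} with compactly supported data, and let
$F=\Lie_TF_1$. Suppose that $S_i\to\infty$ and
\[
 \int_{t_i}^{t_i+S_i}\big(\|F_1\|^2+\|F\|^2+\|\Lie_TF\|^2\big)\,dt\le CS_i .
\]
Let $\zeta_i(t)=\zeta((t-t_i)/S_i)$, with $\zeta\in C_c^\infty((0,1))$. Then, for every compact
$K'\subset U$,
\[
 \frac1{S_i}\int\|\zeta_iF\|^2_{L^2(K')}\,dt\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $u_i(\omega)=\int e^{i\omega t}\zeta_iF\,dt$, and fix $\Lambda>1$ and $\epsilon>0$. We use
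Plancherel's theorem in three ranges of frequency. First,
\[
 \int_{|\omega|\ge\Lambda}\|u_i\|^2d\omega\le C\Lambda^{-2}\int\|\Lie_T(\zeta_iF)\|^2dt
 \le C\Lambda^{-2}S_i .
\]
Next, $\zeta_iF=\Lie_T(\zeta_iF_1)-\zeta_i'F_1$ and $|\zeta_i'|\le C/S_i$, so
\[
 \int_{|\omega|\le1/\Lambda}\|u_i\|^2d\omega\le C\Lambda^{-2}S_i+CS_i^{-1}.
\]
Finally, $d(\zeta_iF)$ and $\delta(\zeta_iF)$ are bounded pointwise by $C|\zeta_i'||F|$, so
Lemma~\ref{L:freq} gives
\[
 \int_{1/\Lambda\le|\omega|\le\Lambda}\|u_i\|^2_{L^2(K')}\,d\omega
 \le C\epsilon^2S_i+C_{\epsilon,\Lambda}S_i^{-1}.
\]
The upper limit of the quantity in the lemma is thus at most $C(\epsilon^2+\Lambda^{-2})$, with $C$
independent of $\epsilon$ and $\Lambda$.
\end{proof}

\subsection{Growth of the local energy}\label{S:growth}

We need the div--curl lemma of Murat and Tartar, in the following form~\cite{RRT}. If
$\alpha_l\rightharpoonup\alpha$ and $\beta_l\rightharpoonup\beta$ weakly in $L^2_{\rm loc}$, and
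if $d\alpha_l$ and $d\beta_l$ are bounded in $L^2_{\rm loc}$, then
$\alpha_l\wedge\beta_l\to\alpha\wedge\beta$ as distributions.

\begin{proof}[Proof of Theorem~\ref{T:general}]
Let $P$ be given by Proposition~\ref{P:neg}. Put $F_0=F_P=dA$, with $A=A_+-A_-$. Let
$F_1=j*F_0$ be the convolution in time with a mollifier $j\in C_c^\infty((-1,1))$, and let
$F=\Lie_TF_1=F_{j'*P}$. We choose $j$ so concentrated that
\begin{equation}\label{negF}
 E[F]<0 .
\end{equation}
By \eqref{Gron},
\begin{equation}\label{moll}
 \|F_1(t)\|+\|F(t)\|+\|\Lie_TF(t)\|\le C\|F_0(t)\| .
\end{equation}
Since $T$ is uniformly timelike outside $\mathcal K$, we also have
\[
 \|F_0(t)\|^2\le C\big(|E[F_0]|+\|F_0(t)\|^2_{L^2(\mathcal K)}\big).
\]

Suppose that \eqref{growth} fails. Then the averages of $\|F_0(t)\|^2$ over some intervals
$[t_i,t_i+S_i]$, with $S_i\to\infty$, are bounded. By \eqref{moll}, Lemma~\ref{L:mean} applies. We
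use it with $\zeta=1$ on $[1/5,4/5]$. Let $K_1\subset K_2\subset\cdots$ be an exhaustion of $U$ by
compact sets, and let $I_i$ be the middle half of the $i$-th interval. For fixed $l$, the average
over $s\in I_i$ of
\[
 N_l(s):=\int_{-l}^{l}\|F(s+t)\|^2_{L^2(K_l)}\,dt
\]
tends to zero as $i\to\infty$. The average of $\|F_0(s)\|^2$ over $I_i$ stays bounded. By
Chebyshev's inequality there are therefore times $s_l$ such that
\[
 N_l(s_l)\le1/l,\qquad\|F_0(s_l)\|\le C ,
\]
with $C$ independent of $l$.

Let $F^{(l)}(t)=F(t+s_l)$. By \eqref{moll} and \eqref{Gron}, $F^{(l)}$ and $\Lie_TF^{(l)}$ are
bounded in $L^2_{\rm loc}(M)$. After passing to a subsequence, $F^{(l)}\rightharpoonup\Psi$. The
limit solves \eqref{Max}, and it is confined because $N_l(s_l)\to0$.

Write $\mathfrak e(F,F)=Q(T,-\nabla t)$, and use the same symbol for the polarisation. For
$\rho\in C_c^\infty(\R)$ with $\rho\ge0$ and $\int\rho=1$, we have
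$E[F]=\int_M\rho(t)\,\mathfrak e(F,F)\,\vol$. By \eqref{current},
\[
 \mathfrak e(F,F)\,\vol=-\tfrac12\,dt\wedge\big(\iota_TF\wedge*F+(-1)^pF\wedge\iota_T{*F}\big).
\]
The exterior derivatives of the four factors $\iota_TF$, $*F$, $F$ and $\iota_T{*F}$ are
$\Lie_TF$, $0$, $0$ and $*\Lie_TF$. The div--curl lemma therefore shows that
$\mathfrak e(F^{(l)},F^{(l)})\to\mathfrak e(\Psi,\Psi)$ as distributions.

Choose $\chi\in C_c^\infty(\Sigma)$, with $0\le\chi\le1$, equal to one near $K$. On the support of
$1-\chi$ the vector $T$ is timelike, and the energy density is non-negative. Hence
\[
 E[F]=E[F^{(l)}]\ge\int_M\rho\,\chi\,\mathfrak e(F^{(l)},F^{(l)})\,\vol
 \longrightarrow\int_M\rho\,\mathfrak e(\Psi,\Psi)\,\vol ,
\]
where we have used that $\chi=1$ on the support of $\Psi$. On the other hand, each $F^{(l)}$ is
generated by an exterior source, namely a time translate of $j'*P$. By weak convergence and
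Lemma~\ref{L:orth},
\[
 \int_M\rho\,\mathfrak e(\Psi,\Psi)\,\vol
 =\lim_{l\to\infty}\int_M\rho\,\mathfrak e(F^{(l)},\Psi)\,\vol=0 .
\]
Thus $E[F]\ge0$, which contradicts \eqref{negF}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AB} S.~Alinhac and M.S.~Baouendi, \emph{A non uniqueness result for operators of principal
type}, Math.\ Z.\ \textbf{220} (1995), 561--568.

\bibitem{Ar} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial
differential equations or inequalities of second order}, J.\ Math.\ Pures Appl.\ \textbf{36} (1957),
235--249.

\bibitem{AH} J.E.~Avron and I.W.~Herbst, \emph{Spectral and scattering theory of Schr\"odinger
operators related to the Stark effect}, Commun.\ Math.\ Phys.\ \textbf{52} (1977), 239--254.

\bibitem{BGP} C.~B\"ar, N.~Ginoux and F.~Pf\"affle, \emph{Wave equations on Lorentzian manifolds and
quantization}, European Mathematical Society, 2007.

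\bibitem{Bognar} J.~Bogn\'ar, \emph{Indefinite inner product spaces}, Springer, 1974.

\bibitem{CPCC} V.~Cardoso, P.~Pani, M.~Cadoni and M.~Cavagli\`a, \emph{Ergoregion instability of
ultracompact astrophysical objects}, Phys.\ Rev.\ D \textbf{77} (2008), 124044.

\bibitem{CNTV} P.T.~Chru\'sciel, L.~Nguyen, P.~Tod and A.~Vasy, \emph{Asymptotically flat
Einstein-Maxwell fields are inheriting}, arXiv preprint (2018), UWThPh-2017-43.

\bibitem{CS} N.~Comins and B.F.~Schutz, \emph{On the ergoregion instability}, Proc.\ Roy.\ Soc.\
London A \textbf{364} (1978), 211--226.

\bibitem{Friedman} J.L.~Friedman, \emph{Ergosphere instability}, Commun.\ Math.\ Phys.\ \textbf{63}
(1978), 243--255.

\bibitem{FH} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues
for $N$-body Schr\"odinger operators}, Commun.\ Math.\ Phys.\ \textbf{87} (1982), 429--447.

\bibitem{LNT} H.~Langer, B.~Najman and C.~Tretter, \emph{Spectral theory of the Klein--Gordon
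equation in Pontryagin spaces}, Commun.\ Math.\ Phys.\ \textbf{267} (2006), 159--180.

\bibitem{Ludwig} D.~Ludwig, \emph{Uniform asymptotic expansions at a caustic}, Comm.\ Pure Appl.\
Math.\ \textbf{19} (1966), 215--250.

\bibitem{MCDP} E.~Maggio, V.~Cardoso, S.R.~Dolan and P.~Pani, \emph{Ergoregion instability of exotic
compact objects: electromagnetic and gravitational perturbations and the role of absorption},
Phys.\ Rev.\ D \textbf{99} (2019), 064007.

\bibitem{Moschidis} G.~Moschidis, \emph{A proof of Friedman's ergosphere instability for scalar
waves}, Commun.\ Math.\ Phys.\ \textbf{358} (2018), 437--520.

\bibitem{Pontryagin} L.S.~Pontryagin, \emph{Hermitian operators in spaces with indefinite metric},
Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ \textbf{8} (1944), 243--280.

\bibitem{RRT} J.W.~Robbin, R.C.~Rogers and B.~Temple, \emph{On weak continuity and the Hodge
decomposition}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{303} (1987), 609--618.

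\bibitem{YE} S.~Yoshida and Y.~Eriguchi, \emph{Ergoregion instability revisited -- a new and general
method for numerical analysis of stability}, Mon.\ Not.\ Roy.\ Astron.\ Soc.\ \textbf{282} (1996),
580--586.

\end{thebibliography}
\end{document}
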